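\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Que}[Thm]{Question}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\def\A{\mathbb{A}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Qb{\overline{\mathbb{Q}}}
\def\sL{\mathcal{L}}
\def\sE{\mathcal{E}}
\def\sO{\mathcal{O}}
\def\Cyc{\mathrm{Cyc}}
\def\Gal{\mathrm{Gal}}
\def\Poly{\mathrm{Poly}}
\def\Spec{\mathrm{Spec}}
\def\av{\mathrm{av}}
\def\crit{\mathrm{crit}}

\begin{document}

\title{Polynomials with infinitely many multipliers in common}
\author{Claude}
\date{Autonomous unpublished manuscript}

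\begin{abstract}
G.-R. Zhang proved that two non-isotrivial families of polynomials with the same multiplier spectrum are intertwined. We show that any infinite set of common multipliers already forces this. More precisely, at a generic parameter the two groups generated by the multipliers meet in a group of finite rank, unless the families have intertwined iterates. We also treat individual pairs. Let $f,g\in\C[z]$ have the same degree, and suppose that $f$ has a disconnected Julia set or is not conjugate to a polynomial over $\Qb$. Then $f$ and $g$ share infinitely many characteristic exponents if and only if $f$ is intertwined with $g$ or with $\overline{g}$. The main tool is a new limit theorem: at every place, the Galois average of the characteristic exponent of a single long cycle approaches the Lyapunov exponent.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
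This article asks how many multipliers two complex polynomials can share without being algebraically related.

\subsection{Multipliers and intertwined polynomials}
Let $f\in\C[z]$ have degree $d\geq2$. We write $f^{\circ n}$ for its iterates, $J(f)$ for its Julia set, and $\overline{f}$ for the polynomial with complex conjugate coefficients. A cycle $Z\subset\C$ of $f$ has \emph{period} $n(Z)=\#Z$ and \emph{multiplier} $\rho(Z)=\prod_{z\in Z}f'(z)$. Let $\Cyc(f)$ be the set of cycles with $\rho(Z)\neq0$; it omits at most $d-1$ cycles.

We write the $\Q$-vector space $\C^\times\otimes_\Z\Q$ additively and denote the class of $x$ by $[x]$. For $Z\in\Cyc(f)$ put
$$\chi(Z)=\frac{\log|\rho(Z)|}{n(Z)}\in\R,\qquad\ell(Z)=\frac{[\rho(Z)]}{n(Z)}\in\C^\times\otimes\Q.$$
The number $\chi(Z)$ is the \emph{characteristic exponent} of $Z$. Set
$$E(f)=\{\chi(Z)\colon Z\in\Cyc(f)\},\qquad\Lambda(f)=\{\ell(Z)\colon Z\in\Cyc(f)\},$$
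and let $M(f)$ be the $\Q$-span of $\Lambda(f)$.

We view $\Qb$ as a subfield of $\C$. We call $f$ \emph{transcendental} if it is not conjugate to an element of $\Qb[z]$. We call it \emph{exceptional} if it is conjugate to $z^d$ or to $\pm T_d$, where $T_d$ is the Chebyshev polynomial.

\begin{Def}
Two polynomials $f,g$ of degree at least $2$ are \emph{intertwined} if the map $(f,g)$ of $\A^2$ leaves invariant a possibly reducible curve that projects onto both axes. By \cite[Theorem~3.39]{FG}, this holds exactly when
\begin{equation}\label{intw}
f^{\circ n}\circ h_1=h_1\circ R\quad\text{and}\quad g^{\circ n}\circ h_2=h_2\circ R
\end{equation}
for some $n\geq1$ and some non-constant polynomials $R,h_1,h_2$.
\end{Def}

The \emph{multiplier spectrum} of $f$ lists, for each $n$, the multipliers of $f^{\circ n}$ at all its fixed points. It determines the conjugacy class of $f$ up to finitely many choices by McMullen \cite{McM}. It determines a general class uniquely by Ji--Xie \cite{JX} and Huguin \cite{Hug24}. The curves along which uniqueness fails were described in \cite[Theorems~1.9 and~1.10]{Zha}:

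\begin{Thm}[Zhang]\label{Zhang}
Let $\phi_1,\phi_2$ be non-isotrivial families of polynomials of degree $d\geq2$, parametrized by an irreducible affine curve $C$, all defined over $\Qb$. Suppose that $\phi_1(t)$ and $\phi_2(t)$ have the same multiplier spectrum for all but finitely many $t\in C(\C)$. Then $\phi_1(t)$ and $\phi_2(t)$ are intertwined.
\end{Thm}

Zhang also puts suitable iterates of $\phi_1(t)$ and $\phi_2(t)$ into one of two normal forms, for all but finitely many $t$. Later, Ji, Xie and Zhang \cite[Theorem~1.2]{JXZb} proved that polynomials over $\Qb$ with the same degree, disconnected Julia sets and the same Lyapunov exponent are intertwined up to complex conjugation. This applies to isolated pairs with the same spectrum, because the full spectrum determines the Lyapunov exponent.

\subsection{Statement of the main results}
We replace equality of the spectra by the existence of infinitely many individual coincidences, which may be arbitrarily sparse.

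\subsubsection*{Individual polynomials}
Our first result involves no family.

\begin{Thm}\label{main}
Let $f,g\in\C[z]$ have degree $d\geq2$. Assume that $J(f)$ is disconnected or that $f$ is transcendental. The following are equivalent:
\begin{enumerate}[(1)]
\item $E(f)\cap E(g)$ is infinite;
\item there are $Z_i\in\Cyc(f)$ and $W_i\in\Cyc(g)$ with $\chi(Z_i)=\chi(W_i)$ for all $i\geq1$, such that $n(Z_i)\to\infty$ and $n(W_i)\to\infty$;
\item $f$ is intertwined with $g$ or with $\overline{g}$;
\item $E(f)$ and $E(g)$ differ by finitely many elements.
\end{enumerate}
\end{Thm}

The implication (2)$\Rightarrow$(3) says that the multipliers of unrelated polynomials are eventually disjoint, period by period:

\begin{Cor}\label{disjoint}
Let $f,g$ be as in Theorem~\ref{main}, with $f$ intertwined with neither $g$ nor $\overline{g}$. Then, for all large $n$, no cycle of $f$ of period $n$ has a multiplier of the same modulus as a cycle of $g$ of period $n$.
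\end{Cor}

Theorem~\ref{main} does not cover two polynomials over $\Qb$ that both have connected Julia sets. For such pairs we prove only that (2) implies equality of the critical heights (Proposition~\ref{critht}).

\subsubsection*{Families}
In the setting of Theorem~\ref{Zhang} we obtain more. Complex conjugation disappears, the degrees and periods are unrestricted, and multiplicative relations of any length are allowed.

\begin{Thm}\label{family}
Let $\phi_1,\phi_2$ be families of polynomials of degrees $d_1,d_2\geq2$, parametrized by an irreducible affine curve $C$, all defined over $\Qb$. Assume that $\phi_1$ is non-isotrivial. Fix one point $t\in C(\C)\setminus C(\Qb)$, and put $f=\phi_1(t)$ and $g=\phi_2(t)$. The following are equivalent:
\begin{enumerate}[(1)]
\item $[\rho(Z)]\in M(g)$ for infinitely many $Z\in\Cyc(f)$;
\item $M(f)\cap M(g)$ has infinite dimension;
\item there are $N_1,N_2\geq1$ and non-constant polynomials $R,\tau,\pi$ with
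$$\tau\circ f^{\circ N_1}=R\circ\tau\quad\text{and}\quad\pi\circ g^{\circ N_2}=R\circ\pi.$$
\end{enumerate}
\end{Thm}

\begin{Rem}
Condition (1) holds whenever $f$ and $g$ have infinitely many multipliers in common. Since $t$ is a generic point of $C$, condition (3) spreads to all but finitely many parameters. If $d_1=d_2$, then $N_1=N_2$, and a periodic component of the curve $\tau(x)=\pi(y)$ shows that the two polynomials are intertwined. The normal forms in \cite[\S~4.2]{Zha} are derived from (3) alone, so they too require only infinitely many common multipliers.
\end{Rem}

\subsubsection*{Galois averages}
Both theorems rest on an arithmetic statement. Let $K$ be a number field, and let $|\cdot|_v$ be an absolute value on $\Qb$ extending the usual or a $p$-adic absolute value on $\Q$. Define a $\Q$-linear map
$$\av_{K,v}\colon\Qb^\times\otimes\Q\to\R$$
by letting $\av_{K,v}([x])$ be the mean of $\log|x'|_v$ over the $K$-conjugates $x'$ of $x$. For $f\in\Qb[z]$ of degree $d\geq2$, put
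\begin{equation}\label{Lyap}
G_v(x)=\lim_{k\to\infty}d^{-k}\log^+|f^{\circ k}(x)|_v,\qquad\sL_v(f)=\log|d|_v+\sum_{f'(c)=0}G_v(c),
\end{equation}
counting critical points with multiplicity. For the usual absolute value on $\C$ we write $v=\infty$ and $\sL=\sL_\infty$. Then $\sL(f)$ is defined for all $f\in\C[z]$, and it is the Lyapunov exponent of the measure of maximal entropy \cite{Prz}.

\begin{Thm}\label{average}
Let $f\in K[z]$ have degree at least $2$. For every $v$,
$$\av_{K,v}(\ell(Z))\longrightarrow\sL_v(f)\qquad\text{as }n(Z)\to\infty,\ Z\in\Cyc(f).$$
\end{Thm}

The idea of averaging multipliers over Galois orbits is due to Huguin \cite{Hug23}; see also \cite{JXZa}. Equidistribution of small points gives only an upper bound in Theorem~\ref{average}, because $\log|f'|_v$ is singular at the critical points. For general small points, equidistribution really does fail against logarithmic singularities \cite{Aut}. Szpiro and Tucker \cite{ST} handled such singularities for the average over \emph{all} solutions of $f^{\circ n}(z)=z$. Theorem~\ref{average} concerns each Galois orbit separately and makes no assumption on the critical orbits.

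Its proof has two steps. First, the number $r$ of conjugates of $Z$ tends to infinity with the period. Second, a discriminant estimate shows that at most one point of the conjugate cycles is extremely close to a given critical point. That point changes the average by only $O(1/r)$, since otherwise its cycle would attract the critical point.

Theorem~\ref{main} then follows by specialization from the transcendence results of Nguyen, Xie and Ji--Xie--Zhang. For Theorem~\ref{family} we use Zhang's idea of applying a theorem of Favre and Gauthier at superattracting parameters. Theorem~\ref{average} shows that almost every cycle supplies such parameters.

\subsection{Organization of the article}
Known results on intertwined polynomials are collected in \S~\ref{S2}. Theorem~\ref{average} is proved in \S~\ref{S3}, and Theorems~\ref{main} and~\ref{family} in \S~\ref{S4}. In \S~\ref{S5} we give two complements and state what remains open.

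\section{Intertwined polynomials and Lyapunov exponents}\label{S2}
We begin with an elementary observation; compare \cite[\S~4.3]{Zha}.

\begin{Lem}\label{semi}
Let $P,Q$ be polynomials of degree at least $2$. Then $\Lambda(P^{\circ n})=n\Lambda(P)$. If $h\circ P=Q\circ h$ for a non-constant polynomial $h$, then $\Lambda(P)$ and $\Lambda(Q)$ differ by finitely many elements.
\end{Lem}
\begin{proof}
If $y\in Z\in\Cyc(P)$, then $\ell(Z)=[(P^{\circ k})'(y)]/k$ for every $k$ with $P^{\circ k}(y)=y$. This gives the first claim. If moreover $h'(y)\neq0$, the chain rule gives $(Q^{\circ k})'(h(y))=(P^{\circ k})'(y)$. Finally, every $Q$-periodic point $x$ is the image of a $P$-periodic point, because an iterate of $P$ maps the finite set $h^{-1}(x)$ into itself.
\end{proof}

We use the following facts from Ritt theory.

\begin{Thm}\label{Ritt}
Let $f,g\in\C[z]$ be non-exceptional of degree $d\geq2$. Let $Y\subset\A^2$ be an irreducible curve, neither horizontal nor vertical, which is periodic of period $n$ under $(f,g)$.
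\begin{enumerate}[(a)]
\item \textup{(Medvedev--Scanlon \cite{MS}; see also \cite{Pak}.)} The relations \eqref{intw} hold for this $n$, with $R$ non-exceptional. If $f=g$, then $Y$ is given by $y=h(x)$ or by $x=h(y)$, where $h$ is a polynomial commuting with an iterate of $f$.
\item \textup{(Ghioca--Nguyen \cite{GN}.)} The period $n$ is bounded in terms of $d$.
\end{enumerate}
Moreover, let $R$ be any non-exceptional polynomial of degree at least $2$.
\begin{enumerate}[(a)]
\setcounter{enumi}{2}
\item \textup{(Pakovich \cite[Theorem~1.6]{Pak}.)} If $P\circ h=h\circ R$ has a non-constant polynomial solution $h$, then it has one of degree bounded in terms of $\deg R$.
\item \textup{(Ritt \cite{Rit}.)} A polynomial of degree at least $2$ that commutes with $R$ has a common iterate with $R$.
\end{enumerate}
\end{Thm}

Let $\Poly^d$ be the variety of polynomials of degree $d$. Let $I_d\subset\Poly^d(\C)^2$ be the set of intertwined pairs of non-exceptional polynomials.

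\begin{Cor}\label{constr}
The set $I_d$ is constructible and defined over $\Qb$.
\end{Cor}
\begin{proof}
For $(f,g)\in I_d$, the image of $(h_1,h_2)$ in \eqref{intw} is a periodic curve. By Theorem~\ref{Ritt}(a)--(c), we can therefore solve \eqref{intw} with $n$, $\deg h_1$ and $\deg h_2$ bounded in terms of $d$. Now apply Chevalley's theorem.
\end{proof}

The function $\sL$ is continuous and proper on the space of monic centered polynomials of degree $d$ \cite{BH}. By \eqref{Lyap}, $\sL(f)\geq\log d$, with strict inequality exactly when $J(f)$ is disconnected. Also $\sL(\overline f)=\sL(f)$, and intertwined polynomials have the same Lyapunov exponent \cite[Lemma~2.1]{JXZb}.

Let $\varphi_f$ denote a B\"ottcher coordinate of $f$, so that $\varphi_f\circ f=\varphi_f^d$ and $G_\infty=\log|\varphi_f|$ near infinity. The next theorem is \cite[Theorem~3.1]{JXZb}. It is deduced there from Xie's theorem \cite[Theorem~1.13]{Xie}, which follows earlier work of Nguyen \cite{Ngu}.

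\begin{Thm}\label{Bott}
Let $f_1,\dots,f_k\in\Qb[z]$, with $k\geq1$, be non-exceptional of the same degree $d\geq2$. Let $x_j\in\Qb$ have sufficiently large modulus in terms of $f_j$, and let $a_j\in\Z\setminus\{0\}$. If $\prod_j\varphi_{f_j}(x_j)^{a_j}$ is algebraic, then $f_j$ and $f_l$ are intertwined for some $j,l$ with $a_j>0>a_l$.
\end{Thm}

We need a slightly more general form of \cite[Theorem~1.2]{JXZb}, which has the same proof.

\begin{Cor}\label{rigid}
Let $f_1,\dots,f_k\in\Qb[z]$ have degree $d\geq2$, and suppose that some $J(f_j)$ is disconnected. If $\sum_ja_j\sL(f_j)=0$ with $a_j\in\Z\setminus\{0\}$, then there are $j,l$ with $a_j>0>a_l$ such that $(f_j,f_l)\in I_d$ or $(f_j,\overline{f_l})\in I_d$.
\end{Cor}
\begin{proof}
Fix a large $m$. Up to a root of unity,
$$\exp\bigl(2d^m(\sL(f_j)-\log d)\bigr)=\prod_c\varphi_{f_j}\bigl(f_j^{\circ m}(c)\bigr)\,\varphi_{\overline{f_j}}\bigl(\overline{f_j^{\circ m}(c)}\bigr),$$
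where $c$ runs over the escaping critical points of $f_j$, with multiplicity. Raise this to the power $a_j$ and multiply over $j$. The left side becomes a power of $d$. The right side is a non-empty product involving only polynomials with disconnected Julia sets, which are non-exceptional. Apply Theorem~\ref{Bott}, and note that $I_d$ is stable under complex conjugation.
\end{proof}

Finally we recall \cite[Theorem~B]{FG}. A marked point of a non-isotrivial family is \emph{active} if it is not persistently preperiodic.

\begin{Thm}[Favre and Gauthier]\label{FG}
Let $P,Q$ be non-isotrivial families of polynomials of degrees at least $2$ over an irreducible curve $C$, with active marked points $a,b$, all defined over $\Qb$. Suppose that $a$ and $b$ are simultaneously preperiodic at infinitely many parameters. Then there are $N_1,N_2\geq1$, $r_1,r_2\geq0$ and families $R,\tau,\pi$ of non-constant polynomials such that
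$$\tau\circ P^{\circ N_1}=R\circ\tau,\quad\pi\circ Q^{\circ N_2}=R\circ\pi,\quad\tau(P^{\circ r_1}(a))=\pi(Q^{\circ r_2}(b)).$$
\end{Thm}

\section{Galois averages of multipliers}\label{S3}
We first make some reductions in Theorem~\ref{average}. If $f$ is exceptional, then $\rho(Z)=\pm d^{n(Z)}$ for all but finitely many $Z$, and $\sL_v(f)=\log|d|_v$. So the theorem holds in this case.

We may also replace $K$ by a finite extension $K'$. Indeed, $\av_{K,v}(\ell(Z))$ is a mean of numbers $\av_{K',v}(\ell(\sigma Z))$ with $\sigma\in\Gal(\Qb/K)$, and each $\sigma Z$ is a cycle of $f$ of period $n(Z)$. Both sides of the theorem are invariant under affine conjugacy. Hence, \emph{throughout this section, $f\in K[z]$ is monic, centered and non-exceptional of degree $d$.}

We use equidistribution of small points in two forms. Part (a) is due to Baker--Rumely, Chambert-Loir and Favre--Rivera-Letelier \cite{BR,CL,FRL}. Part (b) is Yuan's theorem \cite{Yua} at a place of good reduction, where the limit measure is the Dirac mass at the Gauss point.

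\begin{Thm}\label{equi}
\begin{enumerate}[(a)]
\item Let $X_i$ be finite $\Gal(\Qb/K)$-stable sets of periodic points with $\#X_i\to\infty$. Their uniform probability measures converge weakly, on the Berkovich line at $v$, to a measure $\mu_v$ satisfying $\int\log|z-a|_v\,d\mu_v(z)=G_v(a)$ for all $a\in\Qb$.
\item Suppose that $v$ is non-archimedean and that $f$ has $v$-integral coefficients. Let $\gamma_i\in\A^k(\Qb)$ be periodic points of $(f,\dots,f)$ such that each proper subvariety contains only finitely many terms. Let $\Phi\in\Qb[x_1,\dots,x_k]$ have Gauss norm $1$ at $v$, and let $\theta<1$. Then the proportion of $K$-conjugates of $\gamma_i$ at which $|\Phi|_v\leq\theta$ tends to $0$.
\end{enumerate}
\end{Thm}

\subsection{Cycles of bounded degree}
Let $r(Z)$ be the number of $K$-conjugates of the cycle $Z$, regarded as a set. The degree of a point of $Z$ tends to infinity with $n(Z)$, by Northcott's theorem. This does not control $r(Z)$, since the Galois group may rotate the cycle. For example, $z^2$ has infinitely many cycles defined over $\Q$.

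\begin{Prop}\label{degree}
We have $r(Z)\to\infty$ as $n(Z)\to\infty$.
\end{Prop}

Cycles with $r(Z)=1$ lie in the maximal abelian extension of $K$, so their finiteness is contained in the work of Ferraguti and Pagano \cite{FP}. Here the field of definition varies with the cycle. We give a direct proof, using the alternative between Frobenius and inertia that goes back to Amoroso and Dvornicich \cite{AD}.

\begin{proof}
Suppose that infinitely many cycles satisfy $r(Z)\leq r_0$. Choose a prime $p>d$ and an embedding $\Qb\subset\overline{\Q}_p$ for which $f$ has integral coefficients, and write $|\cdot|$ for the absolute value. The points with bounded orbit are those with $|z|\leq1$. Put
$$D=r_0[K:\Q],\qquad\theta=|p|^{1/(Dp^{D+1})}<1.$$
By a \emph{rotation} of a cycle we mean the restriction to it of an iterate of $f$.

\medskip
\textbf{Claim.} If $r(Z)\leq r_0$, then $Z$ has a rotation $\sigma$ such that one of the following holds:
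\begin{enumerate}[(i)]
\item for some $q\in\{p,p^2,\dots,p^D\}$, we have $|\sigma z-z^q|\leq\theta$ for all $z\in Z$;
\item $0<|\sigma z-z|\leq\theta$ for all $z\in Z$.
\end{enumerate}

The stabilizer of $Z$ in $\Gal(\Qb/K)$ commutes with $f$, so it acts on $Z$ by rotations. Let $F$ be the completion of its fixed field, and let $q$ be the size of the residue field of $F$. Then $[F:\Q_p]\leq D$, and $L=F(Z)$ is cyclic over $F$. Write the ramification index of $L/F$ as $e_0p^k$ with $p\nmid e_0$. Since $L/F$ is abelian, $e_0$ divides $q-1$. So a uniformizer $\varpi$ of $L$ satisfies
$$|\varpi|\leq|p|^{1/(Dp^{D+k})}.$$
If $k=0$, a Frobenius element of $\Gal(L/F)$ gives (i).

If $k\geq1$, the wild inertia group is cyclic of order $p^k$. Its lower ramification filtration has $k$ jumps $1\leq l_1<\dots<l_k$. By the Hasse--Arf theorem, $p^j$ divides $l_{j+1}-l_j$ \cite[Chapter~IV, \S~3]{Ser}. Thus $l_k\geq p^{k-1}$. An element $\sigma$ of order $p$ therefore satisfies $|\sigma z-z|\leq|\varpi|^{p^{k-1}}\leq\theta$ on $Z$. It is a non-trivial rotation, so it fixes no point of $Z$. This gives (ii) and proves the Claim.

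\medskip
Take distinct cycles $Z_i$ with $r(Z_i)\leq r_0$, and rotations $\sigma_i$ that all satisfy (i) with the same $q$, or all satisfy (ii). Put $\Phi(x,y)=y-x^q$ in the first case and $\Phi(x,y)=y-x$ in the second. Let
$$\Gamma_i=\{(z,\sigma_iz)\colon z\in Z_i\},\qquad\Gamma=\bigcup_i\Gamma_i.$$
Rotations commute with one another, so the stabilizer of $Z_i$ preserves $\Gamma_i$. This stabilizer has index at most $r_0$. Hence, for all $\gamma\in\Gamma$ and all finite extensions $K'/K$,
\begin{equation}\label{proportion}
|\Phi|\leq\theta\text{ at a proportion at least }1/r_0\text{ of the }K'\text{-conjugates of }\gamma.
\end{equation}

There are only countably many subvarieties over $\Qb$. So if $\Gamma$ were Zariski dense in $\A^2$, it would contain a sequence as in Theorem~\ref{equi}(b), contradicting \eqref{proportion}. Thus the closure of $\Gamma$ has dimension one. Since $(f,f)(\Gamma)=\Gamma$, its one-dimensional components are periodic. Let $Y$ be one of them. It contains infinitely many points of $\Gamma$. Both projections are injective on $\Gamma$, so $Y$ is neither horizontal nor vertical. By Theorem~\ref{Ritt}(a), $Y$ is given by $y=h(x)$ or $x=h(y)$, where $h\in\Qb[z]$ commutes with some $f^{\circ m}$. Accordingly, let $\Phi_1(z)$ be $\Phi(z,h(z))$ or $\Phi(h(z),z)$.

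We check that $\Phi_1$ has Gauss norm $1$. The polynomial $h$ preserves the set of points with bounded orbit, so its coefficients are integral. Its leading coefficient $\zeta$ satisfies $\zeta^{d^m}=\zeta$, so it is a unit. By Theorem~\ref{Ritt}(d), $\deg h$ divides a power of $d$, so it is prime to $p$. Hence the two terms of $\Phi_1$ have different degrees and unit leading coefficients, unless we are in case (ii) with $\deg h=1$.

In that remaining case, write $f=z^d+az^{d-j}+\cdots$ with $a\neq0$ and $2\leq j\leq d$. Then
$$f^{\circ m}=z^{d^m}+d^{m-1}az^{d^m-j}+\cdots.$$
Comparing coefficients in $h\circ f^{\circ m}=f^{\circ m}\circ h$ gives $h(z)=\zeta z$ and $\zeta^j=1$. By (ii), $\zeta\neq1$. Since $j<p$, we get $|\zeta-1|=1$, as required.

Let $K'$ be a finite extension of $K$ containing the coefficients of $h$. Apply Theorem~\ref{equi}(b) over $K'$, with $k=1$, to $\Phi_1$ and to the values of $z$ that parametrize the points of $Y\cap\Gamma$. This contradicts \eqref{proportion}.
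\end{proof}

\subsection{Close pairs of periodic points}
Fix $v$. Let $\C_v$ be the completion of $\Qb$ at $v$, and write $|\cdot|=|\cdot|_v$. In the rest of this section, implied constants depend only on $f$, $K$ and $v$.

Fix a disc in $\C_v$ containing all points within distance $1$ of a periodic or critical point. Choose $A\geq2$ such that, for all $x,y$ in this disc and all critical points $c$,
\begin{equation}\label{Lip}
\begin{aligned}
|f(x)-f(y)|&\leq A|x-y|,\\
|f(x)-f(y)|&\leq A|x-y|\max\{|x-c|,|y-c|\}.
\end{aligned}
\end{equation}
The second bound is possible because the polynomial $(f(x)-f(y))/(x-y)$ vanishes at $(c,c)$. Put
$$\kappa=\log d/\log A,\qquad B=\log(4A).$$

\begin{Lem}\label{attract}
Let $c$ be a critical point. At most one cycle $Z$ contains a point $z$ with $|z-c|\leq e^{-Bn(Z)}$.
\end{Lem}
\begin{proof}
Let $z\in Z$ be such a point, and put $n=n(Z)$ and $\varepsilon=|z-c|$. If $|x-z|\leq\varepsilon$, then \eqref{Lip} gives inductively
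$$|f^{\circ j}(x)-f^{\circ j}(z)|\leq2A^j\varepsilon|x-z|\leq\tfrac12|x-z|\qquad(1\leq j\leq n).$$
Hence $f^{\circ kn}(c)\to z$ as $k\to\infty$. The orbit of $c$ converges to at most one cycle.
\end{proof}

The next lemma is a variant of the discriminant estimates of Baker \cite{Bak} and Benedetto \cite{Ben}, and uses the same kind of basis.

\begin{Lem}\label{energy}
Let $X$ be a $\Gal(\Qb/K)$-stable set of $N\geq2$ periodic points. For $0<\delta\leq1$,
$$\sE(\delta):=\sum_{\substack{z,z'\in X\\z\neq z'}}\log^+\frac{\delta}{|z-z'|}=O\bigl(N^2\delta^\kappa+N\log N\bigr).$$
\end{Lem}
\begin{proof}
Extend each place $w$ of $K$ to $\Qb$, using $v$ for the place below $v$. There are constants $H_w\geq1$, almost all equal to $1$, such that $|x|_w\leq H_we^{G_w(x)}$ on $\C_w$. For $0\leq j<N$ with base $d$ expansion $j=\sum_ij_id^i$, put
$$P_j=\prod_i(f^{\circ i})^{j_i}.$$
This polynomial is monic of degree $j$. It has at most $s=(d-1)(1+\log_dN)$ factors, so $|P_j(x)|_w\leq H_w^se^{jG_w(x)}$. The Vandermonde determinant $\Delta(x_1,\dots,x_N)$ equals $\det(P_j(x_i))$. Therefore
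\begin{equation}\label{Vand}
\log|\Delta(x_1,\dots,x_N)|_w\leq\epsilon_wN\log N+Ns\log H_w+N^2\max_iG_w(x_i),
\end{equation}
where $\epsilon_w=1$ for archimedean $w$ and $\epsilon_w=0$ otherwise.

Write $X=\{z_1,\dots,z_N\}$. All $G_w$ vanish on $X$, and $\Delta(z_1,\dots,z_N)^2\in K^\times$. The product formula and \eqref{Vand} at the other places give
\begin{equation}\label{lower}
\log|\Delta(z_1,\dots,z_N)|\geq-O(N\log N).
\end{equation}

By continuity, we may assume that $\delta\in|\C_v^\times|$. Then there are $x_i\in\C_v$ with $|x_i-z_i|\leq\delta$ and
\begin{equation}\label{spread}
|\Delta(x_1,\dots,x_N)|\geq\prod_{i<j}\max\{|z_i-z_j|,\delta\}.
\end{equation}
For archimedean $v$, average $\log|\Delta|$ over the circles $|x_i-z_i|=\delta$. By Jensen's formula, the mean of $\log|x_i-x_j|$ is at least $\log\max\{|z_i-z_j|,\delta\}$. For non-archimedean $v$, the residue field is infinite, so we can choose the $x_i$ one by one at mutual distance at least $\delta$.

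Let $k=\lfloor\log(1/\delta)/\log A\rfloor$. By \eqref{Lip}, $|f^{\circ k}(x_i)-f^{\circ k}(z_i)|\leq1$. So
$$G_v(x_i)=d^{-k}G_v(f^{\circ k}(x_i))=O(\delta^\kappa).$$
By \eqref{spread},
$$\sE(\delta)\leq2\log|\Delta(x_1,\dots,x_N)|-2\log|\Delta(z_1,\dots,z_N)|.$$
Now apply \eqref{Vand} at $v$ and \eqref{lower}.
\end{proof}

\subsection{Proof of Theorem~\ref{average}}
Let $Z\in\Cyc(f)$ have large period $n$, and put $r=r(Z)$. Let $X$ be the union of the conjugates of $Z$, so that $N=\#X=rn$. Since $f'=d\prod_c(z-c)$, we have
$$\av_{K,v}(\ell(Z))=\log|d|+\sum_{f'(c)=0}\frac1N\sum_{z\in X}\log|z-c|.$$
Fix a critical point $c$. We must show that the inner mean tends to $G_v(c)$.

Put $m(t)=\#\{z\in X\colon|z-c|\leq e^{-t}\}$. For $T\geq2$,
$$\frac1N\sum_{z\in X}\log|z-c|=\frac1N\sum_{z\in X}\log\max\{|z-c|,e^{-T}\}-\frac1N\int_T^\infty m(t)\,dt.$$
The sets $X$ lie in a fixed disc. By Theorem~\ref{equi}(a), the first term on the right tends to $\int\log\max\{|z-c|,e^{-T}\}\,d\mu_v$ as $n\to\infty$. This integral decreases to $G_v(c)$ as $T\to\infty$. So it suffices to prove
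\begin{equation}\label{goal}
\limsup_{n\to\infty}\frac1N\int_T^\infty m(t)\,dt=O(e^{-\kappa T/2}).
\end{equation}

We bound $m(t)$ in four ways. We use that $m\leq1+\sqrt{m(m-1)}$, and that two points counted by $m(t)$ are at distance at most $2e^{-t}$.

First, all cycles in $X$ have period $n$. For large $n$, Lemma~\ref{attract} gives
\begin{equation}\label{m1}
m(t)=0\qquad(t\geq Bn).
\end{equation}

Second, for $t\geq2$ we have $m(t)(m(t)-1)\leq\sE(2e^{1-t})$. By Lemma~\ref{energy},
\begin{equation}\label{m2}
m(t)=O\bigl(Ne^{-\kappa t/2}+\sqrt{N\log N}\bigr)\qquad(t\geq2).
\end{equation}

Third, put $\delta_1=N^{-1/\kappa}$, $T_1=\log(2/\delta_1)$ and $\sE_1=\sE(\delta_1)$. Then $T_1=O(\log N)$ and $\sE_1=O(N\log N)$. For $u>0$, each ordered pair of distinct points counted by $m(T_1+u)$ contributes at least $u$ to $\sE_1$. Hence
\begin{equation}\label{m3}
m(T_1+u)\leq1+\sqrt{\sE_1/u}\qquad(u>0).
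\end{equation}

Fourth, a very close pair stays close under iteration. Suppose that $m(T_1+u)\geq2$ with $u>0$, and let $z\neq z'$ be two of the points counted. Then $|z-z'|\leq\delta_1e^{-u}$, and $u<Bn$ by \eqref{m1}. For integers $0\leq j\leq u/(2B)$, the bound \eqref{Lip} and the injectivity of $f$ on $X$ give
$$0<|f^{\circ j}(z)-f^{\circ j}(z')|\leq\delta_1e^{-u/2}.$$
These ordered pairs of points of $X$ are distinct, because $j<n$. There are at least $u/(2B)$ of them, and each contributes at least $u/2$ to $\sE_1$. So $\sE_1\geq u^2/(4B)$. In other words,
\begin{equation}\label{m4}
m(T_1+u)\leq1\qquad\bigl(u>U:=2\sqrt{B\sE_1}\bigr).
\end{equation}

By \eqref{m1}, \eqref{m3} and \eqref{m4},
$$\int_{T_1}^\infty m(t)\,dt\leq Bn+\int_0^U\sqrt{\sE_1/u}\,du=Bn+O\bigl((N\log N)^{3/4}\bigr).$$
Using \eqref{m2} on $[T,T_1]$, we obtain
$$\frac1N\int_T^\infty m(t)\,dt\leq\frac Br+O\left(e^{-\kappa T/2}+\frac{(\log N)^{3/2}}{N^{1/2}}+\frac{(\log N)^{3/4}}{N^{1/4}}\right).$$
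Since $r\to\infty$ by Proposition~\ref{degree}, this proves \eqref{goal} and the theorem.\qed

\section{Polynomials with common multipliers}\label{S4}
\subsection{Specialization of cycles}
The following lemma lets us apply Theorem~\ref{average} to polynomials with transcendental coefficients.

\begin{Lem}\label{special}
Let $f\in\C[z]$ be monic of degree at least $2$. Let $\sO\subset\C$ be a $\Qb$-algebra containing its coefficients and its periodic points, and let $x\mapsto\tilde x$ be a $\Qb$-algebra homomorphism $\sO\to\Qb$. Each cycle $Z$ of $f$ maps onto a cycle $\tilde Z$ of $\tilde f$, and
$$\widetilde{\rho(Z)}=\rho(\tilde Z)^{n(Z)/n(\tilde Z)}.$$
Moreover, $n(\tilde Z)\to\infty$ as $n(Z)\to\infty$. In particular, if $n(Z)$ is large, then $\tilde Z\in\Cyc(\tilde f)$ and $\ell(\tilde Z)=[\widetilde{\rho(Z)}]/n(Z)$.
\end{Lem}
\begin{proof}
The formula follows from the definition of $\rho$. It remains to show that only finitely many periodic points of $f$ specialize to a given periodic point $x$ of $\tilde f$. Since $f^{\circ m}(z)-z$ splits over $\sO$, it is enough to bound the multiplicity of $x$ as a root of $\tilde f^{\circ m}(z)-z$ independently of $m$.

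This multiplicity is at most $1$ unless the multiplier of $x$ is a root of unity. In that case, $\tilde f^{\circ k}(z)=z+a(z-x)^\nu+\cdots$ for some $k\geq1$, $\nu\geq2$ and $a\neq0$. The polynomial $\tilde f^{\circ m}(z)-z$ divides $\tilde f^{\circ km}(z)-z=ma(z-x)^\nu+\cdots$. So the multiplicity is at most $\nu$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
The implication (1)$\Rightarrow$(2) is clear. The implication (3)$\Rightarrow$(4) follows from \eqref{intw}, Lemma~\ref{semi} and the equality $E(\overline g)=E(g)$. The polynomial $f$ is non-exceptional, so $E(f)$ spans an infinite-dimensional $\Q$-vector space by \cite{JXZa}. This gives (4)$\Rightarrow$(1).

Assume (2). We may take $f$ and $g$ monic and centered. Then $f$ is transcendental exactly when one of its coefficients is. Put
$$(f_1,f_2,f_3,f_4)=(f,\overline f,g,\overline g).$$
Let $\sO_0\subset\C$ be the $\Qb$-algebra generated by the coefficients of these polynomials. Then $V=\Spec\,\sO_0$ is an irreducible affine variety over $\Qb$, and the inclusion $\sO_0\subset\C$ is a generic point $t_0\in V(\C)$. For $t\in V(\C)$, let $f_{j,t}$ be the specialization of $f_j$ at $t$.

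Condition (2) can be written as the algebraic identities
\begin{equation}\label{relation}
\bigl(\rho(Z_i)\rho(\overline{Z_i})\bigr)^{n(W_i)}=\bigl(\rho(W_i)\rho(\overline{W_i})\bigr)^{n(Z_i)},
\end{equation}
where $\overline{Z_i}$ and $\overline{W_i}$ are cycles of $f_2$ and $f_4$. Let $t\in V(\Qb)$. Extend $t$ to the integral closure of $\sO_0$ in $\C$, which contains the periodic points of all the $f_j$. By \eqref{relation} and Lemma~\ref{special}, for large $i$ we obtain cycles $Z_{j,i}\in\Cyc(f_{j,t})$, with periods tending to infinity, such that
$$\ell(Z_{1,i})+\ell(Z_{2,i})=\ell(Z_{3,i})+\ell(Z_{4,i}).$$
Apply $\av_{K,\infty}$, where $K$ contains the coefficients of the $f_{j,t}$. Theorem~\ref{average} gives
\begin{equation}\label{Lsum}
\sL(f_{1,t})+\sL(f_{2,t})=\sL(f_{3,t})+\sL(f_{4,t})\qquad(t\in V(\Qb)).
\end{equation}

Let $\Omega=\{t\in V(\C)\colon\sL(f_{1,t})>\log d\}$, which is open in the complex topology. If $J(f)$ is disconnected, then $t_0\in\Omega$. If $f$ is transcendental, some coefficient of $f_{1,t}$ is non-constant, hence unbounded, and so $\sL(f_{1,t})$ is unbounded. In both cases $\Omega\neq\emptyset$. By \eqref{Lsum} and Corollary~\ref{rigid}, each $t\in\Omega\cap V(\Qb)$ satisfies, with $s=t$, one of the eight conditions
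\begin{equation}\label{eight}
(f_{j,t},f_{l,t})\in I_d\quad\text{or}\quad(f_{j,t},\overline{f_{l,s}})\in I_d\qquad(j\in\{1,2\},\ l\in\{3,4\}).
\end{equation}

Let $\overline V$ be the complex conjugate variety. By Corollary~\ref{constr}, each condition in \eqref{eight} defines a constructible set of points $(t,\overline s)\in V\times\overline V$.

The points $(t,\overline t)$ with $t\in\Omega\cap V(\Qb)$ are Zariski dense in the irreducible variety $V\times\overline V$. Indeed, algebraic points are dense in $\Omega$, so a regular function vanishing at these points vanishes at $(t,\overline t)$ for all $t\in\Omega$. In local coordinates at a smooth point of $\Omega$, its power series in $(t,\overline s)$ is then zero. Consequently one of the conditions \eqref{eight} holds on a dense Zariski open subset of $V\times\overline V$.

Suppose that it is of the first kind. It then defines a dense constructible subset of $V$ over $\Qb$, which must contain $t_0$. So $(f_j,f_l)\in I_d$, and (3) follows.

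Suppose that it is of the second kind. By continuity, $\sL(f_{j,t})=\sL(f_{l,s})$ for all $t,s\in V(\C)$. So $\sL(f_{j,t})$ is constant. By properness, the coefficients of $f_{j,t}$ are bounded, hence constant. Thus $f\in\Qb[z]$, and $f_{1,t}=f$ and $f_{2,t}=\overline f$ for all $t$. Taking complex conjugates, we get $(f_{3-j,s},f_{l,s})\in I_d$ for a Zariski dense set of $s$. This is a condition of the first kind, so (3) follows again.\qed

\subsection{Proof of Theorem~\ref{family}}
After a finite base change, shrinking $C$ and conjugating, we may assume that $C$ is smooth and that both families are monic and centered, with marked critical points. Let $\widehat C$ be the smooth completion of $C$. Evaluation at $t$ identifies $F=\Qb(C)$ with a subfield of $\C$, and $\phi_1,\phi_2$ with $f,g\in F[z]$. Let $\overline F$ be the algebraic closure of $F$ in $\C$.

A \emph{place above} $s\in\widehat C(\Qb)$ is a valuation $w\colon\overline F^\times\to\Q$ extending the order of vanishing at $s$. Its residue field is $\Qb$. We extend $w$ linearly to $\overline F^\times\otimes\Q$. For a finite set $S\subset\widehat C(\Qb)$ containing $\widehat C\setminus C$, let $U_S$ be the common kernel of the places above points outside $S$. Every finite-dimensional subspace of $\overline F^\times\otimes\Q$ lies in some $U_S$.

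\begin{Lem}\label{units}
For each $S$, only finitely many $Z\in\Cyc(f)$ satisfy $\ell(Z)\in U_S$.
\end{Lem}
\begin{proof}
Suppose that $\ell(Z_i)\in U_S$ with $n(Z_i)\to\infty$. Let $u_1,\dots,u_k$ generate the group of units on $\widehat C\setminus S$ modulo constants. The product of the multipliers of the $F$-conjugates $Z'$ of $Z_i$ is such a unit. So the mean of the $\ell(Z')$ has the form $\alpha_i+\sum_jb_{ij}[u_j]$, with $\alpha_i\in\Qb^\times\otimes\Q$ and $b_{ij}\in\Q$.

Let $\Sigma\subset\widehat C(\Qb)\setminus S$ be finite. Let $K$ be a number field containing the $u_j(s)$ and the coefficients of $\phi_1(s)$, for all $s\in\Sigma$. Specialize at a place above $s\in\Sigma$ and apply $\av_{K,\infty}$. All the $Z'$ have period $n(Z_i)$, so Lemma~\ref{special} and Theorem~\ref{average} give
$$\sL(\phi_1(s))=\lim_{i\to\infty}\Bigl(\av_{K,\infty}(\alpha_i)+\sum_jb_{ij}\log|u_j(s)|\Bigr)\qquad(s\in\Sigma).$$
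Linear subspaces of $\R^\Sigma$ are closed. So on every such $\Sigma$, the function $\sL\circ\phi_1$ is a real linear combination of $1,\log|u_1|,\dots,\log|u_k|$. These functions span a finite-dimensional space, so a single combination works on all of $\widehat C(\Qb)\setminus S$. By continuity, $\sL\circ\phi_1$ is harmonic on $\widehat C(\C)\setminus S$.

Let $S_\infty\subset S$ be the set of poles of the coefficients of $\phi_1$. It is non-empty because $\phi_1$ is non-isotrivial. The function $\sL\circ\phi_1$ extends continuously, hence harmonically, to $\widehat C(\C)\setminus S_\infty$. By properness it tends to $+\infty$ at $S_\infty$. This contradicts the minimum principle.
\end{proof}

Lemma~\ref{units} gives (1)$\Rightarrow$(2), and it shows that $\Lambda(f)$ is infinite. If (3) holds, then $N_1\Lambda(f)$ and $N_2\Lambda(g)$ differ by finitely many elements, by Lemma~\ref{semi}. So (3)$\Rightarrow$(1). It remains to assume that (3) fails and to prove that $M(f)\cap M(g)$ has finite dimension. We will enlarge $S$ finitely many times, and we will use the following observation twice.

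\medskip
$(*)$ \emph{Let $P$ be a polynomial with $w$-integral coefficients. Let $x,y$ be $w$-integral fixed points of $P$ with $x\equiv y$ and $P'(x)\equiv0$ modulo $w$. Then $x=y$.}
\medskip

Indeed, the common reduction of $x$ and $y$ is a simple root of the reduction of $P(z)-z$.

\medskip
\emph{Step 1: zeros of multipliers come from active critical points.}
Only finitely many cycles in $\Cyc(f)$ or $\Cyc(g)$ lie in the forward orbit of a critical point. Enlarge $S$ so that their multipliers lie in $U_S$.

Let $w$ be a place above $s\notin S$, and let $Z\in\Cyc(f)$ satisfy $w(\rho(Z))\neq0$. The points of $Z$ are $w$-integral, so $w(\rho(Z))>0$. Hence some $z\in Z$ is congruent to a marked critical point $c$, and $c(s)$ is periodic for $\phi_1(s)$. If $c$ were preperiodic for $f$, then $(*)$, applied to an iterate of $f$, would give $f^{\circ k}(z)=f^{\circ k}(c)$ for large $k$. This is excluded by the choice of $S$. So $c$ is active. The same argument applies to $g$ when $\phi_2$ is non-isotrivial.

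\medskip
\emph{Step 2: $M(f)\cap M(g)\subset U_S$.}
If $\phi_2$ is isotrivial, the multipliers of $g$ are algebraic numbers, so $M(g)\subset U_S$. Otherwise, let $c$ and $c'$ be active critical points of $\phi_1$ and $\phi_2$. Since (3) fails, Theorem~\ref{FG} shows that they are simultaneously preperiodic at only finitely many parameters. Add these parameters to $S$, for all pairs $(c,c')$. By Step~1, each place above a point outside $S$ now vanishes on all of $M(f)$ or on all of $M(g)$.

\medskip
\emph{Step 3: multipliers of $f$ with a common zero are proportional.}
Consider each ordered pair $(c,c')$ of active critical points of $\phi_1$, allowing $c=c'$. If they are simultaneously preperiodic at only finitely many parameters, add these parameters to $S$. Otherwise Theorem~\ref{FG} gives
$$\tau\circ f^{\circ N}=R\circ\tau,\quad\pi\circ f^{\circ N}=R\circ\pi,\quad\tau(f^{\circ r_1}(c))=\pi(f^{\circ r_2}(c')).$$
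In this case, enlarge $S$ so that $R,\tau,\pi$ have integral coefficients outside $S$. Enlarge it also so that $\ell(Z)\in U_S$ for the finitely many $Z\in\Cyc(f)$ that contain a critical point of $\tau$ or $\pi$.

Let $w$ be a place above a point outside $S$. We claim that, for $Z,Z'\in\Cyc(f)$,
\begin{equation}\label{samezero}
w(\ell(Z))\neq0\ \text{ and }\ w(\ell(Z'))\neq0\quad\Longrightarrow\quad\ell(Z)=\ell(Z').
\end{equation}
By Step~1, the reductions of $Z$ and $Z'$ contain those of active critical points $c$ and $c'$. By the choice of $S$, the pair $(c,c')$ is of the second type above. Choose $z\in Z$ and $z'\in Z'$ with $z\equiv f^{\circ r_1}(c)$ and $z'\equiv f^{\circ r_2}(c')$. Put $k=n(Z)n(Z')$. Then $x=\tau(z)$ and $y=\pi(z')$ are congruent fixed points of $R^{\circ k}$. Since $\tau'(z)\neq0$ and $\pi'(z')\neq0$, we have
$$(R^{\circ k})'(x)=\rho(Z)^{Nk/n(Z)},\qquad(R^{\circ k})'(y)=\rho(Z')^{Nk/n(Z')}.$$
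By $(*)$, $x=y$. This proves \eqref{samezero}.

\medskip
\emph{Step 4: conclusion.}
Each element of $\Lambda(f)\setminus U_S$ is non-zero at some place above a point outside $S$. By \eqref{samezero}, that place vanishes on every other element of $\Lambda(f)$. So the elements of $\Lambda(f)\setminus U_S$ are linearly independent modulo $U_S$. Therefore $M(f)\cap U_S$ is spanned by $\Lambda(f)\cap U_S$, which is finite by Lemma~\ref{units}. By Step~2, $M(f)\cap M(g)$ has finite dimension.\qed

\section{Further directions and problems}\label{S5}
So far, Theorem~\ref{average} has been applied only at archimedean places. The finite places give two complements.

\subsection{Connected Julia sets}
For $f\in\Qb[z]$, the \emph{critical height} $\hat h_\crit(f)$ is the sum of the canonical heights of the critical points, counted with multiplicity.

\begin{Prop}\label{critht}
Let $f,g\in\Qb[z]$ have degrees at least $2$ and satisfy condition (2) of Theorem~\ref{main}. Then $\hat h_\crit(f)=\hat h_\crit(g)$. In particular, $f$ is postcritically finite if and only if $g$ is.
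\end{Prop}
\begin{proof}
Let $K$ contain the coefficients and critical points of $f,\overline f,g,\overline g$. By \eqref{relation} and Theorem~\ref{average},
$$\sL_v(f)+\sL_v(\overline f)=\sL_v(g)+\sL_v(\overline g)$$
at every place $v$ of $K$. Sum over $v$ with the usual weights. By \eqref{Lyap} and the product formula, the weighted sum of the $\sL_v(f)$ is $\hat h_\crit(f)$. The critical height is invariant under complex conjugation, so the result follows.
\end{proof}

The critical height is comparable to a Weil height on the moduli space \cite{Ing}. So, for fixed $f\in\Qb[z]$ and a fixed number field, only finitely many conjugacy classes of polynomials of degree $\deg f$ over that field share infinitely many characteristic exponents with $f$. We have not been able to answer the following question.

\begin{Que}
Does Theorem~\ref{main} hold for all non-exceptional polynomials $f$ and $g$ of the same degree?
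\end{Que}

In the remaining case we have $\sL(f)=\sL(g)=\log d$, so the complex Lyapunov exponent cannot distinguish $f$ from $g$.

\subsection{Cycles of different periods}
Corollary~\ref{disjoint} compares cycles of the same period. For many polynomials over $\Qb$ this restriction can be removed.

\begin{Prop}\label{unlabelled}
Let $f,g\in\Qb[z]$ have degree $d\geq2$. Suppose that $J(f)$ is disconnected and that $\sL_v(f)\neq0$ for some non-archimedean $v$. If the sets of multipliers of $f$ and $g$ have infinite intersection, then $f$ is intertwined with $g$ or with $\overline g$.
\end{Prop}
\begin{proof}
Choose cycles $Z_i$ of $f$ and $W_i$ of $g$, with periods tending to infinity, such that $n(Z_i)\ell(Z_i)=n(W_i)\ell(W_i)$. Theorem~\ref{average} at $\infty$ shows that $n(W_i)/n(Z_i)$ tends to $\alpha=\sL(f)/\sL(g)>0$. At $v$ it then gives $\sL_v(f)=\alpha\sL_v(g)$.

Let $p$ be the prime below $v$. For a monic polynomial $P$, each non-zero value $G_v(c)$ equals $d^{-k}\log|P^{\circ k}(c)|_v$ for large $k$. Hence $\sL_v(f)$ and $\sL_v(g)$ lie in $\Q\log p$. Since $\sL_v(f)\neq0$, we get $\alpha=a/b$ with positive integers $a,b$. Apply Corollary~\ref{rigid} to $b\sL(f)-a\sL(g)=0$.
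\end{proof}

For example, the proposition applies to $f=z^d+c$ whenever $c$ is an algebraic integer and $J(f)$ is disconnected, since then $\sL_v(f)=\log|d|_v\neq0$ for $v\mid d$.

Our arguments give no bound on the number of coincidences that is uniform in the pair.

\begin{Que}
Let $f,g$ be as in Corollary~\ref{disjoint}. Is $\#(E(f)\cap E(g))$ bounded in terms of $d$ alone?
\end{Que}

\end{document}
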